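# Superdiffusivity and power-law fluctuations for the directed polymer in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Brownian directed polymer in two space dimensions, in a Gaussian environment that is white in time and has finite range in space. We prove that there is an absolute constant $\varepsilon>0$ such that, at every fixed temperature, the endpoint at time $T$ lies beyond distance $T^{1/2+\varepsilon}$ with probability tending to one, and the free energy fluctuates by more than $T^{\varepsilon}$. In particular, the two-dimensional KPZ equation with spatially smooth noise roughens at a power-law rate at every coupling. The proof rests on the shear invariance that Bakhtin, Cator and Khanin used for the one-dimensional Burgers equation.

## 1. Introduction

### The result

Let $\omega$ be space-time white noise on $[0,\infty)\times\mathbb R^2$, with law $\mathbb P$. Let $\phi\ge0$ be smooth and supported in the disc $B(0,1/2)$, with $\phi(0)>0$ and $\int\phi^2=1$. For a path $\gamma$ and a time interval $I$ put
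$$H_I(\gamma)=\int_I\int_{\mathbb R^2}\phi(x-\gamma_t)\,\omega(dt,dx),\qquad H=H_{[0,T]}.$$
Let $\mathbf E$ denote expectation over planar Brownian motion started at $0$. For $\beta>0$ and a set of paths $A$, define
$$Z(A)=\mathbf E\big[e^{\beta H(\gamma)-\beta^2T/2};A\big].$$
Write $Z=Z_T$ for the total mass and $F=\log Z$ for the free energy. The polymer measure is $\mu=Z(\cdot)/Z$, and $Q(d\omega,d\gamma)=\mathbb P(d\omega)\mu(d\gamma)$ is the joint law of noise and path.

By the Feynman–Kac formula, $F$ has the law of $h(T,0)$, where $h$ solves the KPZ equation [KPZ]
$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,\omega_\phi-\tfrac12\beta^2,\qquad h(0,\cdot)=0,$$
and $\omega_\phi$ is the noise smoothed in space by $\phi$.

**Theorem.** *There is an absolute constant $\varepsilon>0$ such that, for every $\beta>0$ and every $\phi$ as above, as $T\to\infty$,*

(a) $\;Q\big(|\gamma_T|\le T^{1/2+\varepsilon}\big)\to0$;

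(b) $\;\sup_{a\in\mathbb R}\mathbb P\big(|\log Z_T-a|\le T^{\varepsilon}\big)\to0$.

So for large $T$ the mean square displacement is at least $\frac12T^{1+2\varepsilon}$, and $\operatorname{Var}h(T,0)\ge\frac12T^{2\varepsilon}$. In terms of the wandering exponent $\xi$ and the fluctuation exponent $\chi$, the theorem says that
$$\xi>\tfrac12\quad\text{and}\quad\chi>0\qquad\text{in dimension }2+1.$$
Our $\varepsilon$ is very small; simulations suggest $\xi\approx0.62$ and $\chi\approx0.24$. We neither assume nor prove that the exponents exist. The proof uses exact shear invariance and does not cover lattice polymers.

### Previous results

In $d$ space dimensions, the known lower bounds for non-solvable short-range models combine two ingredients. One is the inequality $2\chi\ge1-d\xi$ of Wehr–Aizenman [WA] and Newman–Piza [NP]. The other is some form of the relation $\chi=2\xi-1$. Together they give
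$$\xi\ge\frac3{4+d},\qquad \chi\ge\frac{2-d}{4+d}.$$
For $d=1$, versions of $\xi\ge3/5$ were proved by Licea–Newman–Piza [LNP], Wüthrich [W], Petermann [P] and Bezerra–Tindel–Viens [BTV]. Exact exponents are known for solvable models, for example [BQS].

For $d=2$ these bounds become $\xi\ge1/2$ and $\chi\ge0$. For instance, for the shear-invariant zero-temperature model with two transversal dimensions, Dembin, Elboim, Hadas and Peled prove that the displacement lies between $cT^{1/2}$ and $CT^{3/4}$ [DEHP, Theorems 1.1 and 1.2]. Superdiffusivity for $d\ge2$ has been proved when the noise has long-range correlations [L2, BK].

For short-range noise in $d=2$, the linear growth rate of $\log Z_T$ is now well understood on the lattice [L1, BL, BCT, BN]. The superdiffusive scale in [BCT] is the scale on which the stochastic heat equation self-averages, and does not concern the displacement of the path. Fluctuation results are available when $\beta\to0$ with $T$, and for the limiting stochastic heat flow [CSZ, GT]. Logarithmic superdiffusivity is known for other planar systems that have explicit invariant measures [Y, CET].

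To my knowledge, neither $\xi>1/2$ nor $\chi>0$ was known for any short-range, light-tailed polymer in dimension $2+1$, at any temperature.

### The method

Bakhtin, Cator and Khanin [BCK, Lemma 4.1] use the fact that a shear of space-time preserves the law of the environment and changes the action by an explicit quadratic expression. They convert this into straightness of minimizers. We use shears both to obtain straightness and to build competitors to the polymer.

Suppose the polymer is nearly diffusive. Then shear invariance controls the upper tail of the free energy of confined paths (Section 3). Fix an intermediate time $s$. Given the whole environment, $\gamma_s$ is localized (Section 4). But given only the noise before $s$, or only the noise after $s$, it is nearly uniform on a disc of area about $T$ (Section 5). This last step is where the dimension is critical.

Hence there is a time scale on which neither half of the noise reveals much about $\gamma_s$. Resample the noise in a window of that length around $s$. A second moment argument over a family of shears finds many points whose past and future are both as good as those of the original $\gamma_s$. So resampling tends to increase the free energy, which is impossible (Section 6).

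Several ingredients are borrowed. Comparing disjoint tubes and using nonlinear shears follow [W, P, DEHP]. Lemma 7 is a form of the variance inequality of [WA, NP]. Lemma 5(i) adapts Lacoin's argument [L1]. The choice of scale is an entropy pigeonhole argument in the spirit of [T].

## 2. Notation and two tools

Throughout, $T$ is large and constants $C$ may depend on $\beta,\phi,\varepsilon$. Every condition imposed on $\varepsilon$ says that it is below an absolute constant. Put
$$N=T^\varepsilon,\qquad \eta=\sqrt\varepsilon,\qquad J=\lfloor\tfrac13\log_2T\rfloor-2,\qquad L=2^{J+2}\le T^{1/3}.$$
We take $\varepsilon\le10^{-6}$, so that $N^{1000}\le T^\eta$.

Let $n$ be the power of two in $(T/2N^3,\,T/N^3]$, and let $t_0=T-n$. The *grid times* are $t_0,t_0+L,\dots,T$. Let $M(\gamma)$ be the maximum of $|\gamma_t|$ over the grid times. For $\sqrt T\le r\le\infty$, let $F^r,\mu^r,Q^r$ be the analogues of $F,\mu,Q$ for paths restricted to $\{M\le r\}$. The noise has law $\mathbb P$ under each $Q^r$.

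Let $\mathcal F_t$ be generated by the noise up to time $t$. We write $\gamma(I)$ for the increment of $\gamma$ over $I$. We write $\operatorname{dev}_I$ for the maximal distance on $I$ between $\gamma$ and its linear interpolation. We always take jointly measurable versions of objects that depend on a parameter.

### Shears

For a continuous function $\psi$, set $(\theta_\psi\omega)(t,x)=\omega(t,x+\psi(t))$. This map preserves $\mathbb P$ and the $\sigma$-field generated by the noise in any set of times. Moreover $H(\gamma)\circ\theta_\psi=H(\gamma+\psi)$.

If $\psi$ is piecewise linear with $\psi(0)=0$, put
$$\operatorname{cost}_\psi(\gamma)=\int\psi'\cdot d\gamma+\frac12\int|\psi'|^2dt.$$
The Cameron–Martin formula gives
$$Z(A+\psi)\ \ge\ \exp\Big(-\sup_A\operatorname{cost}_\psi\Big)\;Z(A)\circ\theta_\psi. \tag{1}$$
The same inequality holds for densities in $\gamma_s$, with the paths in $A$ pinned at $\gamma_s=y$ and those in $A+\psi$ pinned at $y+\psi(s)$. These statements hold almost surely for each $\psi$. We use them only for countably many $\psi$ or under an integral sign.

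### Removing the noise from an interval

**Lemma 1.** *Let $I$ be an interval with no grid time in its interior, or any interval if $r=\infty$. Let $\nu$ be the measure $\mu^r$ with $H_I$ removed from the Hamiltonian. If a set of paths $A=A(\omega)$ satisfies $\nu(A)\le p$ almost surely, then $Q^r(A)\le e^{2\beta^2|I|}\sqrt p$. In particular,*
$$Q^r(\operatorname{dev}_I>x)\le2\exp\big(2\beta^2|I|-x^2/2|I|\big).$$

*Proof.* By the Cauchy–Schwarz and Jensen inequalities,
$$\mu^r(A)=\frac{\nu(e^{\beta H_I}1_A)}{\nu(e^{\beta H_I})}\le\sqrt p\;\nu(e^{2\beta H_I})^{1/2}\,\nu(e^{-2\beta H_I})^{1/2}.$$
Take expectations and apply Cauchy–Schwarz again, using that $\nu$ is independent of the noise in $I$. Under $\nu$, given its endpoints, the path on $I$ is a Brownian bridge. Hence $\nu(\operatorname{dev}_I>x)\le4e^{-x^2/|I|}$. ∎

## 3. Straightness and the main reduction

For finite $r\ge\sqrt T$ put
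$$\lambda=Nr^2/T,\qquad\Lambda=N\lambda.$$
All bounds in this section are uniform in $r$.

**Lemma 2 (a reference level).** *There is a finite $\mathcal F_{t_0}$-measurable random variable $q$, depending on $r$, such that*
$$\mathbb P(F<q)\le CN^{-1/2},\qquad \mathbb P(F^{5r}>q+x\lambda)\le Cx^{-0.9}+e^{-\sqrt T}\quad(x>0).$$

*Proof.* Let $F^*=\log Z(|\gamma_t|\le6r\text{ for all }t\in[t_0,T])$. For integers $l\ge1$, choose $\mathcal F_{t_0}$-measurable quantiles $q_l$ with
$$\mathbb P(F^*>q_l\mid\mathcal F_{t_0})\le2^{-l}\le\mathbb P(F^*\ge q_l\mid\mathcal F_{t_0}).$$
For $w\in\mathbb Z^2$ let $\psi_w(t)=26\,rwt/T$ and $X_w=F^*\circ\theta_{\psi_w}$. After time $t_0\ge T/2$, the lines $\psi_w$ are at mutual distance at least $13r$. So the $X_w$ are conditionally independent given $\mathcal F_{t_0}$. By (1),
$$F\ge X_w-500|w|^2r^2/T.$$

Fix $l$ and set
$$k=\big\lfloor(2^{1.1l}N/4000)^{1/2}\big\rfloor,\qquad m=2^{1.05l}\sqrt N,\qquad\zeta_w=q_l\circ\theta_{\psi_w}.$$
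The field $\zeta$ is stationary and $\mathcal F_{t_0}$-measurable. Call $w$ *high* if at most $m$ points $w'$ with $|w'-w|_\infty\le2k$ satisfy $\zeta_{w'}\ge\zeta_w$. The box $\{|w|_\infty\le k\}$ contains at most $m$ high points, as one sees by considering the one with the smallest $\zeta_w$. By stationarity, $\mathbb P(0\text{ is high})\le m/k^2$.

If $0$ is not high, there are more than $m$ points $w$ with $|w|_\infty\le2k$ and $\mathbb P(X_w\ge q_l\mid\mathcal F_{t_0})\ge2^{-l}$. Hence
$$\mathbb P(F<q_l-2^{1.1l}\lambda)\le m/k^2+\exp(-m2^{-l}).$$
These bounds sum over $l$ to at most $CN^{-1/2}$. So
$$q=\sup_l\,(q_l-2^{1.1l}\lambda)$$
satisfies the first claim, and it is finite by Borel–Cantelli.

By construction, $\mathbb P(F^*>q+2^{1.1l}\lambda)\le2^{-l}$ for all $l$. A path with $M\le5r$ and $\operatorname{dev}_I\le\sqrt T$ on every grid interval $I$ stays in the tube that defines $F^*$. By Lemma 1 and Markov's inequality, $F^{5r}\le F^*+1$ outside an event of probability at most $e^{-\sqrt T}$. The second claim follows, since $1/1.1>0.9$. ∎

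Define the event
$$\mathcal B_r=\{F^r\ge q-\Lambda,\ \ F^{5r}\le q+\Lambda\}.$$

**Lemma 3 (straightness).** *For an interval $I\subset[t_0,T]$ and $0<x\le r^2/|I|$,*
$$Q^r\big(\mathcal B_r,\ |\gamma(I)|^2\ge x|I|\big)\le C(\Lambda/x)^{1.9}+Ce^{-N}.$$

*Proof.* We may assume $x\ge32\Lambda$. Let $y=\sqrt{x/2}$. Let $\mathbf e$ be one of the four signed coordinate vectors, and put $Y=\mathbf e\cdot\gamma(I)/\sqrt{|I|}$. It suffices to bound $Q^r(\mathcal B_r,\,Y\ge y)$. This is at most $\mathbb P(E)+e^{-\Lambda}$, where
$$E=\mathcal B_r\cap\{\mu^r(Y\ge y)\ge e^{-\Lambda}\}.$$

Let $\psi_v(0)=0$ and $\psi_v'=-v\,\mathbf e\,1_I/\sqrt{|I|}$. The maps $S_v=\theta_{-\psi_v}$ form a measure-preserving group that leaves $q$ unchanged. For $0\le v\le y$ we have $|\psi_v|\le r$, and on $\{Y\ge y\}$ the cost of $\psi_v$ is $-vY+v^2/2\le-vy/2$. Applying (1) to $\{M\le r,\,Y\ge y\}$ gives
$$F^{5r}\circ S_v\ge q-2\Lambda+vy/2\qquad\text{on }E. \tag{2}$$
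Thus $S_vE\cap E$ is null for $7\Lambda/y\le v\le y$.

Choose at least $y^2/14\Lambda$ values $v\in[y/2,y]$ with spacing $7\Lambda/y$. The corresponding sets $S_vE$ are disjoint up to null sets. By (2) they all lie in $\{F^{5r}\ge q+y^2/8\}$. Lemma 2 now gives
$$\mathbb P(E)\le\frac{14\Lambda}{y^2}\Big(C(\Lambda/y^2)^{0.9}+e^{-\sqrt T}\Big).\qquad∎$$

The exponent $1.9>1$ allows union bounds over dyadic intervals. Sections 4–6 prove the following statement.

**Proposition 4.** *If $\varepsilon$ is a sufficiently small absolute constant and $r=2N\sqrt T$, then $\mathbb P(F^r\ge q-\Lambda)\to0$.*

*Proof of the Theorem from Proposition 4.* For any $r$, the event $\mathcal B_r$ holds unless $F<q$, or $F^{5r}>q+\Lambda$, or $\mu(M\le r)<e^{-\Lambda}$. So for every set of paths $A$,
$$Q(A,\ M\le r)\le Q^r(\mathcal B_r,\ A)+CN^{-1/2}. \tag{3}$$
With Proposition 4 this gives $Q(M\le2N\sqrt T)\to0$. Lemma 1 with $I=[0,T]$ gives $Q(M>T^2)\to0$.

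Suppose that $|\gamma_T|\le N\sqrt T$ and $2N\sqrt T<M\le T^2$. Then $r/2<M\le r$ for one of $O(\log T)$ values $r=2^kN\sqrt T$ with $k\ge2$. Some grid time $t$ therefore has $|\gamma_t-\gamma_T|>r/4$.

The interval $[t,T]$ is a union of dyadic subintervals of $[t_0,T]$, at most one of each length $n2^{-m}\ge L$. Since $\sum_{m\ge0}2^{-m/8}<12.1$, one of them has increment at least $2^{-m/8}r/50$. In Lemma 3 this corresponds to $\Lambda/x\le2500\cdot2^{-3m/4}/N$. By (3), each value of $r$ contributes probability at most
$$C\sum_{m\ge0}2^m\big(2^{-3m/4}/N\big)^{1.9}+CTe^{-N}+CN^{-1/2}\le CN^{-1/2}.$$
This proves (a).

For (b), repeat the disjointness argument of Lemma 3 with $I=[0,T]$, $y=N/\sqrt2$ and
$$E=\{|F-a|\le N,\ \mu(Y\ge y)\ge e^{-N}\}.$$
On $E$ we have $F\circ S_v\ge a-2N+vy/2>a+N$ for $7N/y\le v\le y$. Hence $\mathbb P(E)\le14N/y^2=28/N$. Summing over the four directions,
$$\mathbb P(|F-a|\le N)\le Q(|\gamma_T|\le N\sqrt T)+4(28/N+e^{-N}).$$
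The right side does not depend on $a$ and tends to zero. ∎

## 4. Localization

For $z=(x,x')\in\mathbb R^4$, let $w^\beta_u(z)$ be the expectation of $e^{\beta H_{[0,u]}-\beta^2u/2}$ over the Brownian bridge from $x$ to $x'$. By shear invariance its law does not depend on $z$.

Conditioning on an intermediate point and using Jensen's inequality shows that $\mathbb E\log w_u^\beta\in[-\beta^2u/2,\,0]$ is superadditive in $u$. So the limit
$$\mathfrak f(\beta)=\lim_{u\to\infty}u^{-1}\,\mathbb E\log w^\beta_u$$
exists.

**Lemma 5.**

(i) *$\mathfrak f(\beta)<0$ for every $\beta>0$.*

(ii) *$\mathfrak f(\beta')\le(\beta'/\beta)^2\,\mathfrak f(\beta)$ for $\beta'\ge\beta$.*

(iii) *For $u=N$ and a continuous version of $w_u^\beta$, $\ \sup_{|z|\le T}|u^{-1}\log w_u^\beta(z)-\mathfrak f(\beta)|\to0$ in probability.*

*Proof.* (i) By Jensen's inequality, $\mathbb E\log w_u^\beta\le\mathbb E\log Z_u\le2\log\mathbb E\sqrt{Z_u}$.

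Let $\ell=4^k$ and tile the plane by squares of side $\sqrt\ell$. For a probability measure $\nu$ on $[0,\sqrt\ell)^2$, let $Z_\nu(S)$ be the partition function up to time $\ell$, started from $\nu$ and ending in $S$. Decompose paths according to the squares they visit at multiples of $\ell$. Subadditivity of the square root and independence in time give
$$\mathbb E\sqrt{Z_{m\ell}}\le\Big(\sum_{\text{squares }S}\ \sup_\nu\mathbb E\sqrt{Z_\nu(S)}\Big)^m.$$
We need the sum to be less than $1$ for some $k$. By Jensen's inequality and Brownian scaling, its terms have a summable bound independent of $k$. So it suffices to prove that $\sup_\nu\mathbb E\sqrt{Z_\nu(\mathbb R^2)}\to0$ as $k\to\infty$.

Let $\mathbb P_\gamma$ be the law of the noise with added drift $\beta\phi(x-\gamma_t)$. For any event $A$, Cauchy–Schwarz gives
$$\mathbb E\sqrt{Z_\nu(\mathbb R^2)}\le\mathbb P(A)^{1/2}+\big(\mathbf E_\nu\mathbb P_\gamma(A^c)\big)^{1/2}. \tag{4}$$

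Fix an integer $K$. For each level $i=1,\dots,k$, partition the box $[0,\ell]\times[-K\sqrt\ell,K\sqrt\ell]^2$ into cells of size $4^i\times2^i\times2^i$. For a cell $c$ of level $i$, put $\ell_c=4^i$. Then $g_c=\omega(c)/\ell_c$ is standard normal. Define
$$X=\sum_c\ell_c(g_c^2-1),\qquad A=\{X>\ell k^{2/3}\}.$$
If $c'\subset c$, then $\operatorname{Cov}(g_c^2,g_{c'}^2)=2(\ell_{c'}/\ell_c)^2$, and disjoint cells are independent. Level $i$ has $4K^2(\ell/4^i)^2$ cells. It follows that $\operatorname{Var}X\le CK^2\ell^2k$, so $\mathbb P(A)\to0$.

Under $\mathbb P_\gamma$, each $g_c$ is shifted by a number $m_c\ge0$. Thus $X$ is replaced by
$$X+2\sum_c\ell_cm_cg_c+\sum_c\ell_cm_c^2.$$
Suppose $\gamma$ stays in the box, at distance at least $1$ from its sides. In each time strip $\sigma$ of level $i$, of duration $\ell_\sigma=4^i$, the numbers $m_c$ of that level sum to $\bar m=\beta\int\phi$. So the middle term has standard deviation at most $2\bar m\sum_i\sqrt{4^i\ell}\le4\bar m\ell$.

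Let $n_\sigma$ be the number of cells of that level in $\sigma$ with $m_c>0$. Brownian scaling gives $\mathbf E_\nu n_\sigma\le C$. By Cauchy–Schwarz, applied twice,
$$\sum_c\ell_cm_c^2\ge\bar m^2\sum_\sigma\frac{\ell_\sigma}{n_\sigma}\ge\frac{\bar m^2(k\ell)^2}{\sum_\sigma\ell_\sigma n_\sigma}.$$
By Markov's inequality this is at least $\bar m^2\ell k^{0.9}$, outside a set of paths of probability at most $Ck^{-0.1}$. On the remaining paths $\mathbb P_\gamma(A^c)\to0$ uniformly. Letting $k\to\infty$ and then $K\to\infty$ in (4) proves (i).

(ii) Let $v=(\beta'/\beta)^2$. Write a bridge on $[0,vu]$ as a sum of independent bridges with diffusivities $1/v$ and $1-1/v$. Apply Jensen's inequality to the second bridge, and then remove it by a shear. Rescaling time turns the remaining partition function into $w_u^{\beta'}$ in law. Thus $\mathbb E\log w_{vu}^\beta\ge\mathbb E\log w_u^{\beta'}$.

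(iii) Put $X(z)=\log w_u^\beta(z)$. Gaussian concentration gives $\|X(z)-\mathbb EX(z)\|_k\le C_k\sqrt u$.

Let $H_z$ be the Hamiltonian of a bridge from $0$ to $0$ plus the straight line with endpoints $z$. For each bridge, $V=(H_z-H_{z'})/|z-z'|$ is centered Gaussian with variance at most $Cu$. Two applications of Jensen's inequality give
$$X(z)-X(z')\le\beta|z-z'|\big(\log\mathbf Ee^{\beta H_z+V}-\log\mathbf Ee^{\beta H_z}\big),$$
where $\mathbf E$ now averages over the bridge.

For a centered Gaussian family $Y$ with variances at most $Cu$, we have $\log\mathbf Ee^Y\ge\mathbf EY$ and $\mathbb E\mathbf Ee^Y\le e^{Cu}$. Hence $\|\log\mathbf Ee^Y\|_k\le C_ku$. Exchanging $z$ and $z'$ as well, we get
$$\|X(z)-X(z')\|_k\le C_ku|z-z'|.$$
For $k>4$, Kolmogorov's continuity theorem bounds the oscillation of $X$ on a cube of side $1/u$ by $C_k$ in $L^k$. At most $T^5$ such cubes cover $\{|z|\le T\}$. Therefore
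$$\Big\|\sup_{|z|\le T}|X(z)-\mathbb EX(z)|\Big\|_k\le C_kT^{5/k}\sqrt u,$$
which is $o(u)$ when $k>10/\varepsilon$. ∎

**From now on** $r=2N\sqrt T$, so $\lambda=4N^3$ and $\Lambda=4N^4$. Write $\mathcal B=\mathcal B_r$ and $D=B(0,2r)$.

Call a time $s$ *admissible* if it lies in the middle third of a grid interval. Then $[s-2^J,s+2^J]$ contains no grid time. Say that a property holds *typically* if the $Q^r$-probability that $\mathcal B$ holds and the property fails tends to zero, uniformly in admissible $s$.

Under $\mu^r$, the position $\gamma_s$ has density
$$\rho(y)=\rho_s(y)=Z^-(y)Z^+(y)e^{-F^r}.$$
Here $Z^-(y)$ is the partition function density from $(0,0)$ to $(s,y)$, and $Z^+(y)$ is the partition function from $(s,y)$ to time $T$. Each includes the constraint $|\gamma_t|\le r$ at its own grid times.

**Lemma 6.** *Typically,*
$$\gamma_s\in D,\qquad N^{-10}\le\rho(\gamma_s)\le N,\qquad(\phi*\rho)(\gamma_s)\ge N^{-10}. \tag{5}$$

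*Proof.* By Lemma 1, the path typically stays in $D$ throughout the grid interval containing $s$. With the noise in $[s-1,s+1]$ removed, $\gamma_s$ has density at most $1/\pi$. The set $\{\rho>N\}$ has area at most $1/N$. So Lemma 1 also gives the upper bound on $\rho(\gamma_s)$.

For the lower bounds, let $u=N$, $I=[s,s+u]$ and $c=|\mathfrak f(\beta)|/\beta>0$.

*Step 1: the path collects less than the annealed energy.* Condition on the noise and on $z=(\gamma_s,\gamma_{s+u})$. Markov's inequality for $e^{cH_I}$ gives
$$Q^r\big(H_I>(\beta-c)u\mid\omega,z\big)\le e^{3c^2u/2}\,\frac{w_u^{\beta+c}(z)}{w_u^\beta(z)},$$
where $w$ is computed from the noise in $I$. By Lemma 5(ii), $\mathfrak f(\beta+c)-\mathfrak f(\beta)\le-2c^2$. By Lemma 5(iii), typically $H_I\le(\beta-c)u$.

*Step 2: such a path meets other paths.* Put
$$o(\gamma,\gamma')=\frac1u\int_I\int\phi(x-\gamma_t)\phi(x-\gamma'_t)\,dx\,dt\in[0,1].$$
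Let $h=\beta^{-1}\log N$. Start from the identity
$$1=\mathbf E\,\mathbb E\big[e^{\beta H(\gamma)-\beta^2T/2-F^r};M\le r\big].$$
For each fixed $\gamma$, shift the noise by $(h/u)1_I(t)\phi(x-\gamma_t)$. This adds $h\,o(\gamma,\gamma')$ to $H(\gamma')$, and $o(\gamma,\gamma)=1$. The Cameron–Martin formula for the noise gives
$$1=E_{Q^r}\left[\frac{\exp\big(\beta h-hH_I(\gamma)/u-h^2/2u\big)}{\int e^{\beta h\,o(\gamma,\gamma')}\mu^r(d\gamma')}\right].$$
The denominator is at most $1+N\,O(\gamma)$, where $O(\gamma)=\mu^r\{\gamma':o(\gamma,\gamma')>0\}$. Therefore
$$Q^r\big(H_I\le(\beta-c)u,\ O(\gamma)\le1/N\big)\le2e^{-ch+h^2/2u}\to0.$$
So typically $O(\gamma)>1/N$. Note that $o(\gamma,\gamma')>0$ forces $|\gamma_t-\gamma'_t|\le1$ for some $t\in I$.

*Step 3: the mass at time $s$ lies in a small set.* Lemma 3 with $x=N^7$, together with Lemma 1, gives
$$Q^r\big(\mathcal B,\ \sup_{t\in I}|\gamma_t-\gamma_s|>2N^4\big)\le N^{-5}.$$
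Thus, typically, $\gamma$ avoids this set of paths and the set has $\mu^r$-measure at most $1/2N$. By Step 2, $\gamma_s$ typically belongs to
$$S=\Big\{y:\int_{B(y,5N^4)}\rho\ge\frac1{2N}\Big\}.$$
A maximal disjoint family of such discs has at most $2N$ members. So $S$ is covered by at most $2N$ discs of radius $10N^4$. In particular, $S\cap\{\rho<N^{-10}\}$ has $\rho$-mass at most $C/N$.

Finally, tile the plane by squares of fixed size, so small that $\phi(y-y')\ge\phi(0)/2$ whenever $y,y'$ lie in the same square. At most $CN^9$ squares meet $S$. Among these, the squares of mass less than $2N^{-10}/\phi(0)$ have total mass at most $C/N$. On the others, $\phi*\rho\ge N^{-10}$. ∎

## 5. Describing the polymer with little information

Suppose that Proposition 4 fails. Then along a sequence $T\to\infty$, the event
$$U=\{F^r\ge q-\Lambda\}$$
has probability bounded away from zero. We work along this sequence. By Lemma 2, $\mathbb P(U\setminus\mathcal B)\to0$.

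Let $\mathcal A_0$ be the event that $\mathcal B$ and (5) hold. It depends on the path only through $\gamma_s$. Put $\rho_0(y)=\rho(y)1_{\mathcal A_0}(y,\omega)$. Let $\mathcal F^-$ and $\mathcal F^+$ be generated by the noise before and after time $s$.

### The position

**Lemma 7.** *There is an admissible $s$ such that, for both signs,*
$$\int\mathbb E\big[\mathbb E[\rho_0(y)\mid\mathcal F^\pm]^2\big]\,dy\le N^{34}/T.$$

*Proof.* Choose a smooth nondecreasing $\Phi$ with bounded derivative, such that $|\Phi|\le2\Lambda$ and $\Phi'=1$ on $[-\Lambda,\Lambda]$. Condition on $\mathcal F_{t_0}$. For $s>t_0$, the Malliavin derivative of $\Phi(F^r-q)$ at $(s,x)$ is $\beta\,\Phi'(F^r-q)(\phi*\rho_s)(x)$. The Clark–Ocone formula and the Itô isometry give
$$\beta^2\int_{t_0}^T\!\!\int\mathbb E\Big[\mathbb E\big[\Phi'(F^r-q)(\phi*\rho_s)(x)\mid\mathcal F^-\big]^2\Big]dx\,ds\le4\Lambda^2.$$
Revealing the noise in $[t_0,T]$ backwards gives the same bound with $\mathcal F_{t_0}\vee\mathcal F^+$ in place of $\mathcal F^-$. By Jensen's inequality it then holds with $\mathcal F^+$.

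By (5) and the definition of $\mathcal B$, we have $\rho_0\le N^{11}\Phi'(F^r-q)\,\phi*\rho$. The admissible times have measure $n/3\ge T/6N^3$. So for one of them, the sum of the two integrals in the statement is at most $CN^{22+8+3}/T$. ∎

Fix this $s$ for the rest of the paper.

### The two partial free energies

**Lemma 8.** *There is a deterministic $b_0$ such that, typically,*
$$|\log Z^+(\gamma_s)-b_0|\le N^{92},\qquad|\log Z^-(\gamma_s)-q+b_0|\le N^{92}.$$

*Proof.* Let $Y=\log Z^+(\gamma_s)$. On $\mathcal A_0$,
$$|\log Z^-(\gamma_s)+Y-q|\le2\Lambda. \tag{6}$$
Choose quantiles $b_0\le b_1$ with
$$Q^r(\mathcal A_0,Y<b_0)\le 1/N\le Q^r(\mathcal A_0,Y\le b_0),$$
$$Q^r(\mathcal A_0,Y>b_1)\le 1/N\le Q^r(\mathcal A_0,Y\ge b_1).$$
It suffices to show $b_1-b_0\le N^{91}$. Define
$$V^-=\{y\in D:\log Z^-(y)\ge q-b_0-2\Lambda\},\qquad V^+=\{y\in D:\log Z^+(y)\ge b_1\}.$$
The set $V^\pm$ is $\mathcal F^\pm$-measurable, and $Q^r(\mathcal A_0,\gamma_s\in V^\pm)\ge1/N$ by (6). Lemma 7 and Cauchy–Schwarz give
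$$\mathbb E|V^\pm|\ge TN^{-36}\ge|D|N^{-39}.$$

Define $\widetilde V^+$ like $V^+$, but with the grid constraint relaxed from $r$ to $5r$. Any $y,y'\in D$ are within distance $4r$. By translation invariance, $\mathbb P(y'\in\widetilde V^+)\ge\mathbb P(y\in V^+)$. Averaging over $y$ gives $\mathbb P(y'\in\widetilde V^+)\ge N^{-39}$.

By independence, $\mathbb E|V^-\cap\widetilde V^+|\ge|D|N^{-78}$. So this intersection has area at least $1$ with probability at least $N^{-79}$. On that event, $F^{5r}\ge q+b_1-b_0-2\Lambda$. Lemma 2 yields
$$b_1-b_0\le2\Lambda+C\lambda N^{79/0.9}\le N^{91}.\qquad∎$$

### The shape of the path near time $s$

For $0\le i\le J$ let $W_i=[s-2^i,s+2^i]$. Consider the dyadic intervals
$$I=s+[k2^l,(k+1)2^l]\subset W_J,\qquad k\in\mathbb Z,\ l\ge0.$$
The *scale* $i(I)$ is the least $i$ with $I\subset W_i$. The *depth* is $m(I)=i(I)-l\ge0$. There are at most $2^{m+1}$ intervals of a given scale and of depth $m$. The *energy* of $I$ is $\mathcal E(I)=|\gamma(I)|^2/|I|$.

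Set $G_{-1}=\sqrt{\log T}$. Typically,
$$\mathcal E(I)\le N^52^{2m(I)/3}\ \text{ for all }I,\qquad\operatorname{dev}_I\le\big(G_{-1}2^{i(I)}\big)^{1/2}\ \text{ whenever }|I|=1. \tag{7}$$
Indeed, by Lemmas 3 and 1 the probability of failure on $\mathcal B$ is at most
$$C(J+1)\sum_{m\ge0}2^m\big(N^{-1}2^{-2m/3}\big)^{1.9}+CTe^{-N}+C\sum_{i\ge0}2^i\exp(-2^{i-1}G_{-1}),$$
which tends to zero.

We now define $G_0\le\dots\le G_J$ recursively. Call $i$ a *record* if some interval of scale $i$ satisfies
$$\mathcal E(I)>2\cdot2^{3m(I)/4}G_{i-1}. \tag{8}$$
If $i$ is not a record, put $g_i=0$ and $G_i=G_{i-1}$. If it is a record, make the following choices, breaking ties by a fixed rule.

- Let $I_i$ be an interval of largest energy among those of scale $i$ satisfying (8).
- Put $G_i=2^{g_i}G_{i-1}$, where the integer $g_i$ is determined by $G_i\le\mathcal E(I_i)<2G_i$.
- Choose a signed coordinate vector $\mathbf e_i$ with
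$$\mathbf e_i\cdot\gamma(I_i)\ge(G_i|I_i|/2)^{1/2}. \tag{9}$$

The *profile* $\kappa$ of the path consists of the numbers $g_i$ and the pairs $(I_i,\mathbf e_i)$ at the records.

*There are few profiles.* Assume (7). Comparing it with (8) shows that a record interval has $2^{m/12}<N^5$. Its energy is therefore at most $N^{45}$, and so
$$\sum_ig_i\le45\log_2N. \tag{10}$$
At a record, $g_i\ge\max(1,\,3m(I_i)/4)$. Given $g_i$, the number of choices for $(I_i,\mathbf e_i)$ is thus at most $16\cdot2^{4g_i/3}\le64^{g_i}$. The number of possible profiles is at most
$$\varepsilon^{-45\log_2N}\sum_{g_0,\dots,g_J\ge0}(64\varepsilon)^{\sum g_i}=T^{45\varepsilon\log_2(1/\varepsilon)}(1-64\varepsilon)^{-J-1}\le T^\eta,$$
provided $\varepsilon$ is small.

*The profile confines the path.* By construction, every $I$ satisfies $\mathcal E(I)\le2\cdot2^{3m(I)/4}G_{i(I)}$. So a dyadic interval in $W_j$ of length $2^{j-k}$ has increment at most $2^{-k/8}(2G_j2^j)^{1/2}$. Use binary expansions at times $t\in s+\mathbb Z$, and the second part of (7) between those times. Since $12.1\sqrt2+1<19$, we obtain
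$$|\gamma_t-\gamma_s|\le R_j-1\quad(t\in W_j,\ 0\le j\le J),\qquad\text{where }R_j=20(G_j2^j)^{1/2}. \tag{11}$$
Note that $R_{j-k}\le2^{-k/2}R_j$.

### Marks

For a fixed profile $\kappa$, let $\Gamma_\kappa$ be the set of all paths that satisfy (11) and satisfy (9) at the records of $\kappa$. Given $\gamma_s$, this is a condition on the past together with a separate condition on the future. Let $Z^\pm_\kappa(y)\le Z^\pm(y)$ be the partition functions with these conditions imposed.

For each fixed $\kappa$, the paths in $\Gamma_\kappa$ with $Z^-_\kappa Z^+_\kappa(\gamma_s)<T^{-2\eta}Z^-Z^+(\gamma_s)$ have $\mu^r$-measure at most $T^{-2\eta}$. Summing over at most $T^\eta$ profiles shows that, typically, the path's own profile satisfies
$$Z^-_\kappa(\gamma_s)Z^+_\kappa(\gamma_s)\ge T^{-2\eta}Z^-(\gamma_s)Z^+(\gamma_s). \tag{12}$$
Define the *mark* of the path as
$$\tau=(\kappa,a,b),\qquad a=\lfloor\log Z_\kappa^-(\gamma_s)-q\rfloor,\qquad b=\lfloor\log Z_\kappa^+(\gamma_s)\rfloor.$$

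Let $\mathcal A$ be the event that $\mathcal A_0$, the bounds of Lemma 8, (7) and (12) all hold. Then
$$\mathcal A\subset U,\qquad Q^r(\mathcal A)=\mathbb P(U)-o(1). \tag{13}$$
On $\mathcal A$, each of $a$ and $b$ lies in a deterministic set of at most $3N^{92}$ integers. So $\tau$ lies in a deterministic finite set $\mathcal T$ with
$$|\mathcal T|\,|D|\le T^{1+2\eta}. \tag{14}$$
By (5) and (12), on $\mathcal A$ we also have
$$F^r\le q+a+b+3\eta\log T. \tag{15}$$

## 6. Proof of Proposition 4

Put $\delta=10^{-5}$. Fix an absolute constant $\alpha\in(0,1/100]$ such that every positive integer-valued random variable $k$ satisfies the implication
$$\operatorname{Prob}(k>m)\le16\,\delta^{-2}2^{-m}\ \text{ for all }m\ge1\quad\Longrightarrow\quad E\,e^{2\alpha k}\le1.05. \tag{16}$$
Such an $\alpha$ exists by dominated convergence. The constant $\varepsilon$ is chosen after $\alpha$.

### Step 1. A scale that carries almost no information

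Let $Q'=Q^r(\,\cdot\mid\mathcal A)$. On $\mathcal T\times D\times\{\text{noises}\}$, let $\mathfrak m$ be the product of counting measure, Lebesgue measure and $\mathbb P$. Under $Q'$, the triple $(\tau,\gamma_s,\omega)$ has a density $p(\tau,y,\omega)$ with respect to $\mathfrak m$, and
$$\sum_\tau p(\tau,y,\omega)\le\rho_0(y)/Q^r(\mathcal A).$$

For each $(\tau,y)$ define the past and future *cones*
$$K^\pm=\big\{(t,x):\ \pm(t-s)>0,\ \ |x-y|\le R_i\text{ for every }i\le J\text{ with }t\in W_i\big\}.$$
There is no spatial restriction at times outside $W_J$. By (11), $Z_\kappa^\pm(y)$ depends only on the noise in $K^\pm$. Also, $q$ depends only on the noise in $K^-$.

Let $\mathcal C^\pm_{-1}$ be generated by $\tau$, $y$ and the noise in $K^\pm$. For $0\le i\le J$, let $\mathcal C^\pm_i$ be generated by $\tau$, $y$ and the noise in $K^\pm$ at times outside $W_i$. These $\sigma$-fields decrease in $i$. Put
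$$p_i^\pm=E_{\mathfrak m}[\,p\mid\mathcal C_i^\pm].$$
We omit the sign in statements that hold for both signs.

Lemma 7 and Jensen's inequality give $\int p_{-1}^2\,d\mathfrak m\le T^{\eta-1}$. Using Jensen's inequality again, together with (14),
$$E_{Q'}\log p_{-1}\le(\eta-1)\log T,\qquad E_{Q'}\log(1/p_J)\le(1+2\eta)\log T.$$
So the relative entropies $d_i=E_{Q'}\log(p_{i-1}/p_i)\ge0$ satisfy
$$\sum_{i=0}^Jd_i\le3\eta\log T.$$
Let $x_i=\log_+(p_{i-1}/p_i)$. By the bound $\log_+v\le(v-1)_+$ and Pinsker's inequality,
$$E_{Q'}x_i\le d_i+\int(p_i-p_{i-1})_+\,d\mathfrak m\le d_i+\sqrt{d_i}.$$
Since $\log T\le3J$, Cauchy–Schwarz gives $E_{Q'}\sum_ix_i\le14\sqrt\eta\,J$.

Define the events
$$E_j^\pm=\big\{p_i^\pm\le e^{\alpha(j-i)}p_j^\pm\ \text{ for all }-1\le i<j\big\}.$$
If $E_j$ fails, then $x_{i+1}+\dots+x_j>\alpha(j-i)$ for some $i<j$. Starting from the largest failing index, cover all failing indices greedily by disjoint blocks $(i,j]$ of this kind. This shows that at most $\alpha^{-1}\sum_ix_i$ indices fail.

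By (10), at most $3000\,\varepsilon J$ indices $j$ have a record in $(j-20,j]$. So if $\varepsilon$ is small in terms of $\alpha$, there is a deterministic $j\in[J/2,J]$ with
$$Q'\big(E_j^-\cap E_j^+\cap\{\text{no record in }(j-20,j]\}\big)\ge1-10^{-4}.$$

Fix this $j$ and define
$$f^\pm=\frac{p_{-1}^\pm}{p_j^\pm}\,1_{E_j^\pm},\qquad\bar f^\pm=E_{\mathfrak m}[f^\pm\mid\mathcal C_j^\pm]\le1,$$
with $f^\pm=0$ where $p_j^\pm=0$. Then $\bar f^\pm=Q'(E_j^\pm\mid\mathcal C_j^\pm)$ holds $Q'$-almost surely. By Markov's inequality, with $Q'$-probability at least $0.97$,
$$\bar f^-\ge0.99,\qquad\bar f^+\ge0.99,\qquad\text{there is no record in }(j-20,j]. \tag{17}$$

In Steps 2–4 we **fix a deterministic pair $(\tau,y)$** whose profile has no record in $(j-20,j]$, and we work under $\mathbb P$. Let $\mathcal G_i$ be generated by all the noise at times outside $W_i$. For almost every such pair, the following facts hold almost surely.

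**(F1)** $f^\pm$ depends only on the noise in $K^\pm$, and $\mathbb E[f^\pm\mid\mathcal G_j]=\bar f^\pm$.

**(F2)** $f^\pm\le e^{\alpha(j+1)}$, and $\mathbb E[f^\pm\mid\mathcal G_i]\le e^{\alpha(j-i)}$ for $0\le i<j$.

**(F3)** If $f^->0$ then $Z_\kappa^-(y)\ge e^{q+a}$. If $f^+>0$ then $Z^+_\kappa(y)\ge e^b$.

To see this, note that noise outside a cone is independent of noise inside it. For functions of the noise in the cone, conditioning on $\mathcal G_i$ is therefore the same as conditioning on $\mathcal C_i$. This gives (F1) and $\mathbb E[p_{-1}\mid\mathcal G_i]=p_i$. Then (F2) follows from the definition of $E_j$ and the bound
$$f\le\frac{p_{-1}}{p_j}\,1\{p_i\le e^{\alpha(j-i)}p_j\}.$$
For (F3), each inequality defines a $\mathcal C_{-1}^\pm$-measurable event outside which $p$ vanishes. Hence $p_{-1}^\pm$ vanishes outside it too.

### Step 2. A family of cheap shears

Let $\ell=2^j$ and $G=G_j$. Moving the path sideways by $\delta R_j$ costs a small multiple of $G$. We pay for this by straightening the last record interval.

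Suppose there is a record at or before $j$, and let $(I,\mathbf e)$ belong to the last such record. Then $|I|\le2^{-20}\ell$, and $\mathbf e\cdot\gamma(I)\ge(G|I|/2)^{1/2}$ on $\Gamma_\kappa$. Let $\psi_0$ be the continuous function that vanishes outside $W_j$ and satisfies
$$\psi_0'=-\tfrac14\sqrt{G|I|}\,\Big(\frac{1_I}{|I|}-\frac1{2\ell}\Big)\mathbf e\qquad\text{on }W_j.$$
On $\Gamma_\kappa$ we have $|\gamma(W_j)|\le2R_j=40\sqrt{G\ell}$. Therefore
$$\int\psi_0'\cdot d\gamma+\int|\psi_0'|^2\le-\frac G{4\sqrt2}+5G\sqrt{|I|/\ell}+\frac G{16}\le-\frac G{10}.$$
If there is no such record, put $\psi_0=0$. In that case $G=\sqrt{\log T}$.

For $|z|\le\delta R_j$ define
$$v_z(t)=z\,(1-|t-s|/\ell)_+,\qquad\psi_z=\psi_0+v_z.$$
On $\Gamma_\kappa$,
$$\int v_z'\cdot d\gamma+\int|v_z'|^2\le\frac{2|z|R_j+2|z|^2}{\ell}\le1600\,\delta G\le\frac G{50}.$$
Since $\frac12|\psi_z'|^2\le|\psi_0'|^2+|v_z'|^2$, in both cases $\operatorname{cost}_{\psi_z}\le\sqrt{\log T}$ on $\Gamma_\kappa$.

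The shear $\psi_z$ vanishes outside $W_j$. So it changes neither the grid constraint nor any $\mathcal G_j$-measurable quantity, such as $q$. Put
$$f_z^\pm=f^\pm\circ\theta_{\psi_z},\qquad y_z=y+\psi_0(s)+z.$$
By (F3) and the pinned form of (1),
$$f_z^-f_z^+>0\quad\Longrightarrow\quad Z^-(y_z)Z^+(y_z)\ge\exp\big(q+a+b-\sqrt{\log T}\big). \tag{18}$$

### Step 3. The second moment

Let $X$ be the average of $f_z^-f_z^+$ over the disc $|z|\le\delta R_j$. Given $\mathcal G_j$, the families $(f_z^-)_z$ and $(f_z^+)_z$ are independent of each other. By (F1),
$$\mathbb E[X\mid\mathcal G_j]=\bar f^-\bar f^+.$$

For $z\ne z'$, let $k$ be the least positive integer with $|z-z'|>4\cdot2^{-k/2}R_j$. We claim that, for each sign,
$$\mathbb E[f_zf_{z'}\mid\mathcal G_j]\le e^{\alpha k}. \tag{19}$$
If $k>j$, this follows from $f\le e^{\alpha(j+1)}$ and $\bar f\le1$.

Otherwise let $i=j-k$. For $t\in W_i$,
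$$|\psi_z(t)-\psi_{z'}(t)|\ge|z-z'|/2>2R_i.$$
So the two sheared cones are disjoint during $W_i$. Hence $f_z$ and $f_{z'}$ are conditionally independent given $\mathcal G_i$. Shears preserve $\mathbb P$ and $\mathcal G_i$, so (F2) gives $\mathbb E[f_z\mid\mathcal G_i]\le e^{\alpha k}$. Therefore
$$\mathbb E[f_zf_{z'}\mid\mathcal G_j]\le e^{\alpha k}\,\mathbb E[f_{z'}\mid\mathcal G_j]\le e^{\alpha k},$$
which proves (19).

For independent uniform points $z,z'$ in the disc, $\operatorname{Prob}(k>m)\le16\,\delta^{-2}2^{-m}$. By (16) and (19),
$$\mathbb E[X^2\mid\mathcal G_j]\le1.05.$$
On the $\mathcal G_j$-measurable event $\{\bar f^-\ge0.99,\ \bar f^+\ge0.99\}$, the Paley–Zygmund inequality gives
$$\mathbb P(X\ge0.1\mid\mathcal G_j)\ge\frac{0.88^2}{1.05}>\frac12. \tag{20}$$

### Step 4. The conditional median is large

By (F2), $f_z^-f_z^+\le e^{2\alpha(j+1)}\le T^\alpha$. Also $R_j^2\ge400\cdot2^{J/2}\ge T^{1/6}$. So when $X\ge0.1$, the set $\{z:f_z^-f_z^+>0\}$ has area at least
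$$0.1\,\pi\delta^2R_j^2\,T^{-\alpha}\ge T^{1/8}.$$
Integrating (18) over this set gives $F^r\ge q+a+b+\frac19\log T$.

Let $\operatorname{med}$ be a conditional median of $F^r$ given $\mathcal G_j$ under $\mathbb P$. It does not depend on $(\tau,y)$. By (20),
$$\operatorname{med}\ge q+a+b+\tfrac19\log T\qquad\text{a.s. on }\{\bar f^-\ge0.99,\ \bar f^+\ge0.99\}. \tag{21}$$

### Step 5. The contradiction

Statement (21) holds for almost every $(\tau,y)$ with no record in $(j-20,j]$. The law of $(\tau,\gamma_s,\omega)$ under $Q'$ is absolutely continuous with respect to $\mathfrak m$. So the inequality in (21) holds $Q'$-almost surely on the event (17), for the path's own mark.

Since $3\eta<1/9$, comparison with (15) gives $Q'(F^r<\operatorname{med})\ge0.97$. By (13),
$$\mathbb P(U,\ F^r<\operatorname{med})\ge0.97\,\mathbb P(U)-o(1). \tag{22}$$

On the other hand, $U=\{F^r\ge q-\Lambda\}$, and the threshold $q-\Lambda$ is $\mathcal G_j$-measurable. Condition on $\mathcal G_j$.

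- If $q-\Lambda\ge\operatorname{med}$, then $U\cap\{F^r<\operatorname{med}\}$ is empty.
- Otherwise $U$ contains $\{F^r\ge\operatorname{med}\}$. That event has conditional probability at least $1/2$, while $\{F^r<\operatorname{med}\}$ has conditional probability at most $1/2$.

In both cases, $U\cap\{F^r<\operatorname{med}\}$ carries at most half the conditional probability of $U$. Thus
$$\mathbb P(U,\ F^r<\operatorname{med})\le\tfrac12\,\mathbb P(U).$$
This contradicts (22), because $\mathbb P(U)$ is bounded away from zero.

The conditions imposed on $\varepsilon$ involved only absolute constants. The parameters $\beta$ and $\phi$ affected only how large $T$ must be. This proves Proposition 4 and the Theorem. ∎
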